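\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}[theo]{Lemma}
\newtheorem{cy}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\inte}{\operatorname{int}}

\title{Infinite Burnside groups acting on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the free Burnside group $B(m,n)$ of large odd exponent
acts faithfully by homeomorphisms on every sphere of dimension at
least $4$. This solves in the negative the Burnside problem for
homeomorphism groups of compact manifolds. The action on $S^4$ is the
one-point compactification of a smooth proper action on the standard
$\R^4$.
\end{abstract}

\tableofcontents

\section{Introduction}

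\subsection{History of the problem}

Burnside asked in 1902 whether a finitely generated periodic group has
to be finite. Schur proved that this is so for groups of complex
matrices, and Golod found the first counterexamples. Novikov and Adian
showed that the free Burnside group $B(m,n)$, with $m\ge2$ generators
and the identity $x^n=1$, is infinite for all large odd $n$ (see
\cite{Ad1}). Adian \cite{Ad2} later proved that it is not amenable, so
it is also a counterexample to von Neumann's problem. Ol'shanskii
developed a geometric approach to these groups and used it to
construct the Tarski monsters \cite{book}.

All these groups are defined by infinite presentations, and one would
like to know whether such behaviour can occur in the topology of
compact manifolds. A group can be attached to a compact manifold in
two ways. The first is as the fundamental group, and then the question
is one of finite presentability. This was the motivation of
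Ol'shanskii and Sapir \cite{OS} for constructing a finitely presented
non-amenable torsion-by-cyclic group. An infinite finitely presented
periodic group has recently been announced in \cite{OA}.

The second way is as a group of transformations. Here the question is
attributed to Farb and to Ghys (see \cite{Fi,HKR}).

\begin{quote}
Is every finitely generated periodic group of homeomorphisms of a
compact connected manifold finite?
\end{quote}

Compactness is essential, since every countable group is the deck
group of some non-compact surface. The answer is positive for the
circle, by H\"older's theorem. Guelman and Liousse \cite{GL} proved
that it is positive for closed orientable surfaces of genus at least
$2$. For the $2$-sphere, Conejeros \cite{Co} treated $2$-groups of
bounded exponent, and Hurtado, Kocsard and Rodr\'{\i}guez Hertz
\cite{HKR} treated groups of bounded exponent that consist of
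area-preserving diffeomorphisms. Rebelo and Silva \cite{RS} obtained
finiteness for symplectomorphisms of certain $4$-manifolds.

There is also an obstruction valid in all dimensions. By a theorem of
Mann and Su \cite{MS}, the ranks of the elementary abelian $p$-groups
acting faithfully on a given compact manifold are bounded. This
excludes the Grigorchuk group and the Gupta--Sidki groups. It also
excludes the free Burnside groups of large exponent divisible by $2^9$
(see \cite{IO}). We are not aware of any earlier example of an
infinite finitely generated periodic group acting faithfully on a
compact manifold.

An action is called \emph{proper} if every compact set meets only
finitely many of its translates. We prove the following.

\begin{theo}\label{main}
Let $m\ge2$, and let $n$ be a sufficiently large odd number. Then the
following hold.
\begin{enumerate}
\item\label{m1} $B(m,n)$ acts faithfully and properly on the standard
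$\R^4$ by $C^\infty$ diffeomorphisms.
\item\label{m2} For every $d\ge4$, the group $B(m,n)$ acts faithfully
on the sphere $S^d$ by homeomorphisms which have a common fixed point
and are smooth away from it.
\item\label{m3} For every $d\ge4$, the group
$\operatorname{Homeo}(S^d)$ has a finitely generated infinite
non-amenable subgroup of exponent $n$.
\end{enumerate}
\end{theo}

To get part \ref{m2} from part \ref{m1}, let the group act trivially
on the second factor of $\R^d=\R^4\times\R^{d-4}$ and add a point at
infinity. Part \ref{m3} follows from part \ref{m2} and Adian's
theorem. So only part \ref{m1} requires a proof.

\begin{remark}
The smoothness in part \ref{m2} cannot be extended to the fixed point.
Indeed, a $C^1$ diffeomorphism of finite order of a connected manifold
is determined by its derivative at a fixed point. Hence a finitely
generated periodic group of $C^1$ diffeomorphisms with a common fixed
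point is linear, and it is finite by Schur's theorem.

The dimension in part \ref{m1} cannot be lowered either. A finitely
generated group acting smoothly and properly on $\R^3$ is virtually
the fundamental group of a compact $3$-manifold. This follows from the
core theorem for orbifolds \cite{FM} and geometrization \cite{BMP}.
Such a group, if infinite, has elements of infinite order.

We do not settle the Burnside problem for diffeomorphism groups of
compact manifolds, or for homeomorphisms of $S^2$ and $S^3$.
\end{remark}

\subsection{Thickenings of Cayley complexes}\label{thick}

We now state the two theorems from which part \ref{m1} follows.
Consider a presentation
\begin{equation}\label{pres}
G=\langle a_1,\dots,a_m\mid A_1^{k_1},\ A_2^{k_2},\ \dots\rangle ,
\end{equation}
where each $A_i$ is a non-empty cyclically reduced word whose order in
$G$ is exactly $k_i\ge1$. Its \emph{Cayley complex} $K$ is obtained
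from the Cayley graph as follows. For each $i$ and each coset
$g\langle A_i\rangle$, we attach \emph{one} $2$-cell along the closed
path that starts at $g$ and is labeled by $A_i^{k_i}$. The complex $K$
is simply connected. It is not locally finite if there are infinitely
many relators.

An edge of a subcomplex $L$ is \emph{free} if the boundaries of the
$2$-cells of $L$ traverse it exactly once in total. Deleting a free
edge together with the $2$-cell containing it is an \emph{elementary
collapse}. We say that $L$ \emph{collapses to a graph} if all of its
$2$-cells can be deleted by a sequence of elementary collapses.

\begin{theo}\label{coll}
Let $n$ be a sufficiently large odd number. Then Ol'shanskii's
presentation of $B(m,n)$ has the form (\ref{pres}), and every finite
subcomplex of its Cayley complex collapses to a graph.
\end{theo}

\begin{theo}\label{manif}
Let $G$ be given by (\ref{pres}), with Cayley complex $K$. Then $G$
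acts faithfully, smoothly and properly on an open $4$-manifold $M$
with the following properties.
\begin{enumerate}
\item If $K$ is contractible, then $M\times\R$ is diffeomorphic to
$\R^5$.
\item If every finite subcomplex of $K$ collapses to a graph, then $M$
is diffeomorphic to $\R^4$.
\end{enumerate}
\end{theo}

Theorem \ref{coll} and part 2 of Theorem \ref{manif} give part
\ref{m1} of Theorem \ref{main}.

Part 1 of Theorem \ref{manif} loses one dimension, but it applies to
more groups. Ol'shanskii's presentations of the Tarski monsters are
aspherical, and his description of their relation modules means that
$K$ is contractible \cite[\S\S25--28 and Theorem 31.1]{book}. So there
are simple examples as well.

\begin{cy}
For every sufficiently large prime $p$ there is an infinite simple
$2$-generated group, all of whose proper non-trivial subgroups have
order $p$, which acts faithfully by homeomorphisms on $S^d$ for every
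$d\ge5$.
\end{cy}

\subsection{Outline of the proofs and plan of the paper}

The manifold $M$ is a thickening of $K$ with one handle for each cell.
For torsion-free groups with finite classifying spaces, producing
proper actions on Euclidean spaces in this way is a classical idea due
to Stallings (see \cite{BKK}). The use of one-point compactifications
as a source of $C^0$ actions on spheres is also well known; compare
\cite{We}.

Two features of $B(m,n)$ have to be taken into account. Its cells have
non-trivial stabilizers, and we let these rotate the $2$-handles about
their cocores. Infinitely many cells meet each edge, and we allow the
attaching regions to accumulate, keeping only the interior of each
finite stage.

In dimension at least $5$, nothing more than asphericity is needed. In
dimension $4$ there are many contractible open manifolds other than
$\R^4$, and we need handles that cancel geometrically. This is what
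Theorem \ref{coll} provides.

Theorem \ref{coll} is not a formal consequence of the asphericity
proved in \cite{book}. There, two cells of a diagram are cancelled
whenever they are joined by a suitable path that is trivial in a
smaller rank, and the cancellation may create new cells. For
collapsing we may cancel only cells that share an edge. We show that
the diagrams which are reduced in this weaker sense still satisfy
condition A of \cite{book}.

The induction is that of \cite[Lemmas 19.4 and 19.5]{book}, and it
needs one additional step. If two cells with the same image in $K$ run
alongside each other for a long time, then they must share an edge.
Otherwise a third cell would be squeezed between them, and its image
would be a round polygon lying close to an almost geodesic arc. A
related analysis of narrow contiguity diagrams appears in
\cite[Section 3]{OS}.

Section \ref{maps} lists the facts from \cite{book} that we use. In
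Section \ref{complex} we study the cells of $K$, and in Section
\ref{pfcoll} we prove Theorem \ref{coll}. The manifold is constructed
in Section \ref{constr} and identified in Section \ref{pfman}. These
last two sections do not depend on Sections
\ref{maps}--\ref{pfcoll}.

\section{Maps and diagrams}\label{maps}

We follow \cite[Chapters 4--6]{book}. The material on A-maps is also
reviewed in \cite[Section 2]{OS}. Fix positive parameters
\[
\iota\ll\zeta\ll\varepsilon\ll\delta\ll\gamma\ll\beta\ll\alpha\ll1 ,
\]
each sufficiently small in terms of those to its right, such that
$n=\iota^{-1}$ is an odd integer. Put $\bar\alpha=\frac12+\alpha$ and
$\bar\beta=1-\beta$.

\subsection{Bonds and contiguity subdiagrams}

Besides the cells corresponding to relators, a diagram may contain
$0$-cells, whose labels are freely trivial. Inserting $0$-cells
(\emph{$0$-refinement}) makes the contours of the other cells simple
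and disjoint. From now on the word \emph{cell}, applied to a diagram,
means a cell corresponding to a relator. Each cell $\Pi$ has a rank
$r(\Pi)\ge1$. The rank $r(\Delta)$ of a diagram is the largest rank of
its cells, or $0$ if it has none.

A \emph{$0$-bond} is a band of $0$-cells joining two edges that carry
the same letter and lie on contours of cells or on the contour of the
diagram. It plays the role of a common edge.

A \emph{contiguity subdiagram} $\Gamma$ of a cell $\pi$ to a cell
$\Pi$ is a disc subdiagram, containing neither $\pi$ nor $\Pi$, that
lies between two bonds joining these cells. Bonds of all ranks are
defined by induction in \cite[\S14]{book}. The contour of $\Gamma$ is
$p_1q_1p_2q_2$, where the \emph{contiguity arcs} $q_1$ and $q_2$ lie
on $\partial\pi$ and $\partial\Pi$, and $p_1,p_2$ are the \emph{side
arcs}. The \emph{degree} of the contiguity is $|q_1|/|\partial\pi|$.

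Sections of the contour of a diagram may replace $\Pi$, or both $\pi$
and $\Pi$, in this definition. In particular $\Gamma$, viewed as a
diagram on its own, is a contiguity subdiagram between its sections
$q_1$ and $q_2$.

\subsection{Condition A}

A diagram is an \emph{A-map} if it satisfies the following conditions.
\begin{itemize}
\item[A1] The contour of each cell of rank $j$ is cyclically reduced
and has length at least $nj$.
\item[A2] Each subpath of length at most $\max(j,2)$ of such a contour
is geodesic in the diagram.
\item[A3] If a cell has a contiguity subdiagram of degree at least
$\varepsilon$ to a cell $\Pi$, then the contiguity arc on $\Pi$ is
shorter than $(1+\gamma)r(\Pi)$.
\end{itemize}
A section $q$ of the contour is \emph{smooth of rank $k$} if it
satisfies the two analogous conditions.
\begin{itemize}
\item[S1] Each subpath of $q$ of length at most $\max(k,2)$ is
geodesic in the diagram.
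\item[S2] If a cell has a contiguity subdiagram of degree at least
$\varepsilon$ to $q$, then the contiguity arc on $q$ is shorter than
$(1+\gamma)k$.
\end{itemize}

The next lemma collects Lemmas 15.3, 15.4, 15.8, Theorem 17.1 and
Corollary 17.1 of \cite{book}.

\begin{lm}\label{A}
Let $\Delta$ be a disc A-map.
\begin{enumerate}
\item[(1)] The side arcs of a contiguity subdiagram between two smooth
sections of ranks $j$ and $k$ are shorter than $\zeta n\min(j,k)$.
\item[(2)] Suppose that a cell $\sigma$ has a contiguity subdiagram of
degree $\psi$ to a smooth section $q$. Then $\psi<\bar\alpha$, the
side arcs are shorter than $\zeta n\,r(\sigma)$, and the contiguity
arc on $q$ is longer than $(\psi-2\beta)|\partial\sigma|$.
\item[(3)] If $\partial\Delta=qt$ and $q$ is smooth, then
$\bar\beta|q|\le|t|$.
\item[(4)] Every cell $\sigma$ satisfies
$\bar\beta|\partial\sigma|<|\partial\Delta|$.
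\end{enumerate}
\end{lm}

The following lemma describes thin quadrangles. Its first two parts
are Lemmas 17.2 and 17.4 of \cite{book}. The third part is Lemma 17.5
followed by part (3) of Lemma 17.3.

\begin{lm}\label{Q}
Let $\Delta$ be a disc A-map with contour $p_1q_1p_2q_2$, where $q_1$
and $q_2$ are smooth. Let $k$ be the smaller of their ranks.
\begin{enumerate}
\item[(1)] Suppose that $|q_1|+|q_2|>0$ and
$|p_1|+|p_2|\le\gamma(|q_1|+|q_2|)$. Then either there is a $0$-bond
between $q_1$ and $q_2$, or some cell has disjoint contiguity
subdiagrams to $q_1$ and to $q_2$ whose degrees add up to more than
$\bar\beta$.
\item[(2)] If $|p_1|,|p_2|<\zeta nk$, then $r(\Delta)<k$, and every
cell has perimeter less than $3\gamma^{-1}\zeta nk$.
\item[(3)] Put $\mu=\gamma^{-1}(|p_1|+|p_2|+k)$. If
$|q_1|,|q_2|\ge\mu$, then every vertex of either of these sections is
joined to the other by a path shorter than $\mu+\gamma^{-1}k$.
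\end{enumerate}
\end{lm}

\subsection{The presentation of $B(m,n)$}

Ol'shanskii's presentation \cite[\S18]{book} is built by induction,
starting from the free group $G(0)$ on $a_1,\dots,a_m$. A statement
holds \emph{in rank $i$} if it holds in $G(i)$. A non-empty word is
\emph{simple in rank $i$} if in rank $i$ it is conjugate neither to a
power of a shorter word nor to a power of a period of rank at most
$i$.

The \emph{periods of rank $j$} form a maximal set of words of length
$j$ that are simple in rank $j-1$ and pairwise non-conjugate, up to
inversion, in rank $j-1$. One obtains $G(j)$ from $G(j-1)$ by adding
the relators $A^n$ for these periods. The corresponding cells have
rank $j$. The union of these presentations defines $B(m,n)$
\cite[\S19]{book}.

A word is \emph{$A$-periodic} if it is a subword of a power of $A$.
The \emph{phase vertices} of a path with such a label are those at
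which a copy of $A$ begins or ends. Two sections, or a section and a
cell, with $A$-periodic and $A^{-1}$-periodic labels are
\emph{compatible} if a phase vertex of one is joined to a phase vertex
of the other by a simple path whose label is trivial in the
appropriate rank \cite[\S13]{book}. In particular, that label is
trivial in $B(m,n)$.

A diagram is \emph{reduced} if no two of its cells are compatible in
this way. Two compatible cells of rank $j$ can be replaced by cells of
smaller ranks. This lowers the \emph{type} of the diagram, that is,
the lexicographically ordered list of the numbers of cells of each
rank, starting from the highest. Hence any disc diagram can be
replaced by a reduced one with the same boundary label and no larger
rank.

The three parts of the next lemma come from Lemma 19.3, Lemmas 19.4
and 19.5, and Lemma 19.2 of \cite{book}, respectively.

\begin{lm}\label{B}
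\begin{enumerate}
\item[(1)] A period of rank $j$ is simple in every rank less than $j$.
If two periods are conjugate up to inversion in a rank less than both
of their ranks, then they are equal.
\item[(2)] A reduced diagram is an A-map. If a section of its contour
has an $A^{\pm1}$-periodic label, where $A$ is a period, and no cell
is compatible with this section, then the section is smooth of rank
$|A|$.
\item[(3)] Let $p_1q_1p_2q_2$ be the contour of a reduced disc diagram
of rank $i$. Suppose that the labels of $q_1$ and $q_2$ are periodic
with periods $B$ and $A$, respectively, both simple in rank $i$.
Suppose also that
\[
|q_1|\ge\varepsilon n|B|,\quad |q_2|\ge(1+\gamma)|A|,\quad
|p_1|,|p_2|<\zeta n\min(|A|,|B|).
\]
Then $A$ is conjugate to $B^{\pm1}$ in rank $i$. If moreover $A$ is
the word $B^{\pm1}$, then $q_1$ and $q_2$ are compatible.
\end{enumerate}
\end{lm}

\section{The Cayley complex of $B(m,n)$}\label{complex}

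In this section and the next, $K$ is the complex built as in Section
\ref{thick} from the relators $A^n$ of $B(m,n)$. We write $d$ for the
distance in the Cayley graph. For two vertices $x,y$ of the boundary
polygon of a $2$-cell $C$, we write $d_C(x,y)$ for their distance
along this polygon. The \emph{rank} of $C$ is the length of its
period.

\subsection{The shape of a cell}

\begin{lm}\label{round}
Let $x,y$ be vertices of the boundary polygon of a $2$-cell $C$ of
rank $j$. Then $d(x,y)\ge\bar\beta\,d_C(x,y)$. If
$d_C(x,y)\le\max(j,2)$, then $d(x,y)=d_C(x,y)$.
\end{lm}

\begin{proof}
Let $A$ be the period of $C$. Let $q$ be a shortest arc of the polygon
from $x$ to $y$, and let $t$ be a geodesic from $x$ to $y$ in the
Cayley graph.

\medskip
{\bf Case 1.} $|q|\le\max(j,2)$. Suppose that $|t|<|q|$. A reduced
diagram with contour $qt^{-1}$ has perimeter less than $4j$. By Lemmas
\ref{B}(2) and \ref{A}(4), all of its cells have rank less than $j$.
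So the label of $q$ equals a shorter word in rank $j-1$.

If $|q|\le j$, then a cyclic shift of $A$ equals a shorter word in
rank $j-1$, which contradicts the simplicity of $A$. Otherwise $j=1$,
and a reduced word equals a shorter word in the free group, which is
also impossible.

\medskip
{\bf Case 2.} $|q|>\max(j,2)$. Consider all reduced paths $q'$ from
$x$ to $y$ in the polygon, allowing them to wind around it. Each has
an $A^{\pm1}$-periodic label and length at least $|q|$. Among all disc
diagrams with contour $q't^{-1}$, for all these $q'$, choose one of
the smallest type. It is reduced.

Suppose that it has a cell compatible with $q'$. Cut this cell out, as
in \cite[Lemma 13.3]{book}. The type decreases, and $A^{\pm n}$ is
inserted into the label of $q'$ at a phase vertex. After free
reduction this gives another of the paths under consideration,
contrary to our choice.

Therefore $q'$ is smooth by Lemma \ref{B}(2). Now Lemma \ref{A}(3)
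gives $|t|\ge\bar\beta|q'|\ge\bar\beta|q|$.
\end{proof}

In particular, the boundary of every $2$-cell is embedded in the
Cayley graph. Hence every period has order exactly $n$, and the
presentation has the form (\ref{pres}).

The next lemma says that a small cell cannot lie along a large one.

\begin{lm}\label{four}
Let $C$ and $D$ be $2$-cells of $K$. Put $P=|\partial D|$, and suppose
that $|\partial C|>2P$. Then some vertex of $\partial D$ is at
distance more than $2\beta P$ from $\partial C$.
\end{lm}

\begin{proof}
Suppose not. Choose vertices $x_0,x_1,x_2,x_3$ in this cyclic order on
$\partial D$, so that consecutive ones are at $d_D$-distance at most
$P/4+1$ and opposite ones are at $d_D$-distance at least $P/2-1$.
Choose vertices $y_i$ of $\partial C$ with $d(x_i,y_i)\le2\beta P$.
Indices are taken modulo $4$.

Recall that $P\ge n$. Applying Lemma \ref{round} to $C$, and then to
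$D$, we get
\begin{align*}
d_C(y_i,y_{i+1})&\le\bar\beta^{-1}(P/4+1+4\beta P)<0.3P,\\
d_C(y_i,y_{i+2})&\ge d(y_i,y_{i+2})\ge\bar\beta(P/2-1)-4\beta P>0.4P.
\end{align*}

By the first inequality, the four points $y_i$ lie on an arc of
$\partial C$ of length less than $0.9P<|\partial C|/2$. On this arc
$d_C$ is the metric of a real interval. Any four real numbers satisfy
\[
|y_0-y_2|+|y_1-y_3|\le
\max\bigl(|y_0-y_1|+|y_2-y_3|,\ |y_1-y_2|+|y_3-y_0|\bigr).
\]
In our situation the left side exceeds $0.8P$, while the right side is
less than $0.6P$. This is a contradiction.
\end{proof}

\subsection{Unfolded diagrams}

Let $\Delta$ be a spherical diagram over our presentation. Once the
image of one vertex is chosen, the labels determine a map from the
$1$-skeleton of $\Delta$ to the Cayley graph, and this map does not
increase distances.

Let $\Pi$ be a cell with label $A^{\pm n}$. Since $A$ is not a proper
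power, the phase vertices of $\Pi$ are well defined, and their images
form a coset $g\langle A\rangle$. We call the corresponding $2$-cell
of $K$ the \emph{image} of $\Pi$.

\begin{df}
The diagram $\Delta$ is \emph{unfolded} if no $0$-bond joins two cells
with the same image. This includes the case of a bond from a cell to
itself.
\end{df}

An unfolded diagram is not assumed to be reduced. It may contain
compatible cells, as long as they do not share an edge.

\begin{prop}\label{key}
Let $\Gamma$ be a disc subdiagram of an unfolded spherical diagram
$\Delta$. Then:
\begin{enumerate}
\item[(a)] $\Gamma$ is an A-map;
\item[(b)] every section of $\partial\Gamma$ that lies on the contour
of a cell $\Pi$ outside $\Gamma$ is smooth of rank $r(\Pi)$.
\end{enumerate}
\end{prop}

\begin{proof}
We prove (a) and (b) together, by induction on the number of cells of
$\Gamma$.

Condition A1 is clear. Conditions A2 and S1 follow from Lemma
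\ref{round}, because a path whose image is geodesic in the Cayley
graph is geodesic in $\Gamma$.

Conditions A3 and S2 are two cases of one assertion. Let $\pi$ be a
cell of $\Gamma$. Let $\Gamma'\subset\Gamma$ be a contiguity
subdiagram of degree at least $\varepsilon$, either of $\pi$ to a cell
$\Pi$ of $\Gamma$, or of $\pi$ to a section lying on a cell $\Pi$
outside $\Gamma$. Write $\partial\Gamma'=p_1q_1p_2q_2$, with $q_1$ on
$\pi$ and $q_2$ on $\Pi$, and put $j=r(\pi)$, $k=r(\Pi)$. We must show
that $|q_2|<(1+\gamma)k$.

Assume the contrary. We reach a contradiction in four steps.

\medskip
1. \emph{The subdiagram $\Gamma'$ is thin.} It does not contain $\pi$,
so it has fewer cells than $\Gamma$. It does not contain $\Pi$ either.
By induction, $\Gamma'$ is an A-map in which $q_1$ and $q_2$ are
smooth of ranks $j$ and $k$. Lemmas \ref{A}(1) and \ref{Q}(2) give
\begin{equation}\label{thin}
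|p_1|,|p_2|<\zeta n\min(j,k),\qquad r(\Gamma')<\min(j,k).
\end{equation}

\medskip
2. \emph{The cells $\pi$ and $\Pi$ have the same image.} Take a
reduced disc diagram with the same boundary label as $\Gamma'$ and of
rank at most $r(\Gamma')$. By (\ref{thin}) and Lemma \ref{B}(1), the
periods of $\pi$ and $\Pi$ are simple in that rank. We also have
$|q_1|\ge\varepsilon nj$ and $|q_2|\ge(1+\gamma)k$, so Lemma
\ref{B}(3) applies to the reduced diagram.

Thus the two periods are conjugate up to inversion, and by Lemma
\ref{B}(1) they are equal. In particular $j=k$. The last assertion of
Lemma \ref{B}(3) now shows that some phase vertex of $q_1$ and some
phase vertex of $q_2$ have the same image in the Cayley graph.

This conclusion depends only on the boundary label, so it holds in
$\Gamma'$ as well. Hence $\pi$ and $\Pi$ have a common image $C$, and
both $q_1$ and $q_2$ are mapped into $\partial C$.

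\medskip
3. \emph{A cell is squeezed between $q_1$ and $q_2$.} By (\ref{thin}),
\[
|p_1|+|p_2|<2\zeta nj<\gamma\varepsilon nj\le\gamma|q_1| ,
\]
so Lemma \ref{Q}(1) applies to $\Gamma'$. A $0$-bond between $q_1$ and
$q_2$ would join $\pi$ to $\Pi$. By Step 2 this is impossible, since
$\Delta$ is unfolded.

Hence some cell $\sigma$ of $\Gamma'$ has disjoint contiguity
subdiagrams $\Gamma_1,\Gamma_2$ to $q_1,q_2$, of degrees
$\psi_1,\psi_2$, with $\psi_1+\psi_2>\bar\beta$. Put $s=r(\sigma)$ and
$P=|\partial\sigma|=ns$. By Lemma \ref{Q}(2),
\begin{equation}\label{small}
s<j,\qquad P<3\gamma^{-1}\zeta nj<\tfrac12|\partial C|.
\end{equation}

\medskip
4. \emph{The image of $\sigma$ lies along $\partial C$.} Let
$t_i\subset\partial\sigma$ and $u_i\subset q_i$ be the contiguity arcs
of $\Gamma_i$, for $i=1,2$. By Lemma \ref{A}(2), each $\psi_i$ is less
than $\bar\alpha$, so each exceeds $\bar\beta-\bar\alpha>0.4$. The
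same lemma shows that the side arcs of $\Gamma_i$ are shorter than
$\zeta P$ and that $|t_i|,|u_i|>0.3P$.

By induction, $\Gamma_i$ is an A-map in which $t_i$ and $u_i$ are
smooth of ranks $s$ and $j$. Since $s=\iota P\le\zeta P$, the number
$\mu$ in Lemma \ref{Q}(3) is at most $3\gamma^{-1}\zeta P<0.3P$. By
that lemma, every vertex of $t_i$ is within distance
$4\gamma^{-1}\zeta P<\beta P$ of $u_i$.

The arcs $t_1$ and $t_2$ have no common edges, and their total length
exceeds $\bar\beta P$. So every vertex of $\partial\sigma$ is within
distance $\beta P$ of $t_1\cup t_2$, and therefore within distance
$2\beta P$ of $q_1\cup q_2$.

Let $D$ be the image of $\sigma$. We have shown that every vertex of
$\partial D$ is within distance $2\beta P$ of $\partial C$. In view of
(\ref{small}), this contradicts Lemma \ref{four}.
\end{proof}

\section{Proof of Theorem \ref{coll}}\label{pfcoll}

Consider a combinatorial map from a cell decomposition of the
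$2$-sphere to a $2$-complex. An edge of the sphere is a \emph{folding
edge} if the two face sides adjacent to it are mapped to the same side
of the same $2$-cell. A $2$-complex is \emph{diagrammatically
reducible} if every such map has a folding edge. We use the following
result.

\begin{lm}[Corson and Trace \cite{CT}]\label{ct}
If a combinatorial $2$-complex is simply connected and
diagrammatically reducible, then each of its finite subcomplexes
collapses to a graph.
\end{lm}

We saw after Lemma \ref{round} that the presentation of $B(m,n)$ has
the form (\ref{pres}). By Lemma \ref{ct}, it remains to show that $K$
is diagrammatically reducible.

Suppose that some combinatorial map from a sphere to $K$ has no
folding edge. The boundary of a $2$-cell of $K$ is embedded, so it
traverses each edge at most once. Consequently the faces on the two
sides of any edge of the sphere have different images in $K$.

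Pull back the labels and apply a $0$-refinement. We obtain a spherical
diagram $\Delta$ whose $0$-bonds correspond to the edges of the
original decomposition. Thus $\Delta$ is unfolded.

Let $\Pi$ be a cell of $\Delta$, and let $\Gamma$ be the complementary
disc. Write $\partial\Gamma=qt$ with $|t|=1$, so that $|q|\ge n-1$. By
Proposition \ref{key}, $\Gamma$ is an A-map and $q$ is smooth. Lemma
\ref{A}(3) then gives $\bar\beta(n-1)\le1$, which is false. This
proves Theorem \ref{coll}. \qed

\section{The manifold $M$}\label{constr}

From now on $G$ is any group given by a presentation (\ref{pres}), and
$K$ is its Cayley complex. We refer to \cite[Chapter 4]{GS} for handle
decompositions.

\subsection{The attaching regions}

Let $H$ be the orientable $4$-dimensional handlebody with one
$0$-handle and with $1$-handles $h_1,\dots,h_m$. We identify
$\pi_1(H)$ with the free group on $a_1,\dots,a_m$. The part of
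$\partial H$ belonging to $h_s$ is $[0,1]\times S^2$, and
$\{\frac12\}\times S^2$ is the belt sphere of $h_s$.

\begin{lm}\label{tori}
There are pairwise disjoint, smoothly embedded solid tori
$T_i\cong S^1\times D^2$ in $\partial H$, for $i=1,2,\dots$, such that
$T_i$ runs over the $1$-handles exactly as prescribed by the cyclic
word $A_i$. Each letter $a_s^{\pm1}$ of $A_i$ contributes one tube
$[0,1]\times(\text{disc})$ in $h_s$.
\end{lm}

\begin{proof}
Suppose that $T_1,\dots,T_{i-1}$ have been chosen. They occupy
finitely many disjoint discs in each belt sphere. They meet the
boundary of the $0$-handle in thin neighborhoods of finitely many
disjoint arcs.

For each letter of $A_i$, choose an unused point of the corresponding
belt sphere, and take the segment through this point along the handle.
The part of $\partial H$ belonging to the $0$-handle is a connected
$3$-manifold, and it stays connected after the earlier tubes are
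removed. So we can join the segments by disjoint arcs there, in the
cyclic order of the letters of $A_i$.

We obtain a smooth simple closed curve disjoint from the earlier tori.
Since $\partial H$ is orientable, a thin tubular neighborhood of this
curve is the required solid torus.
\end{proof}

The tori $T_i$ accumulate in $\partial H$ if there are infinitely many
of them. The construction below is arranged so that this does not
matter.

\subsection{The $2$-handles and the action}

Let $\tilde H\to H$ be the regular covering with deck group $G$. Its
$0$-handles and $1$-handles correspond to the vertices and edges of
the Cayley graph.

The element $A_i$ has order $k_i$ in $G$. Hence the components of the
preimage of $T_i$ correspond to the cosets of $\langle A_i\rangle$,
that is, to the $2$-cells $c$ of $K$ belonging to the $i$-th relator.
Each component $T_c$ covers $T_i$ with degree $k_i$. We parametrize
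$T_c$ by $S^1\times D^2$ so that this covering is
\[
(z,w)\longmapsto(z^{k_i},w).
\]
In these coordinates, an element of $G$ that carries $T_c$ to $T_{c'}$
has the form $(z,w)\mapsto(\lambda z,w)$ with $\lambda^{k_i}=1$.

Attach a $2$-handle $h_c=D^2\times D^2$ along each $T_c$. The same
formula $(z,w)\mapsto(\lambda z,w)$ extends the action of $G$ over the
$2$-handles.

Let $K_j$ be the subcomplex of $K$ consisting of the Cayley graph and
the $2$-cells of the first $j$ relators. Let $M_j$ be the union of
$\tilde H$ and the corresponding $2$-handles. This is a $4$-manifold
with boundary, and its handle decomposition is locally finite.

We define the smooth structure along the attaching regions by means of
the radial coordinate in the handles and a collar of $\partial\tilde
H$ lifted from $H$. Then $G$ acts smoothly on $\inte M_j$, and $\inte
M_j$ is an open submanifold of $\inte M_{j+1}$. Put
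\[
M=\bigcup_{j}\inte M_j ,
\]
where a set is open if its intersection with every $\inte M_j$ is
open.

\begin{lm}\label{action}
The space $M$ is a connected orientable smooth $4$-manifold without
boundary, on which $G$ acts faithfully, smoothly and properly. Its
homotopy groups are those of $K$.
\end{lm}

\begin{proof}
The space $M$ is a countable increasing union of open subsets, each of
which is a connected orientable smooth manifold. Any two points lie in
one of these subsets, so $M$ is Hausdorff. Thus $M$ is a smooth
manifold.

The action is faithful because $G$ permutes the $0$-handles freely. A
compact subset of $M$ lies in some $\inte M_j$, where it meets only
finitely many handles. Each handle of $M_j$ meets only finitely many
others, and the stabilizer of each handle is finite. Hence the action
is proper.

Finally, $M_j$ deformation retracts onto the union of the cores of its
handles. This gives homotopy equivalences between $\inte M_j$ and
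$K_j$ that commute with the inclusions up to homotopy. Every compact
subset of $M$ lies in some $\inte M_j$, and every compact subset of
$K$ lies in some $K_j$. So we can pass to the direct limit of the
homotopy groups.
\end{proof}

\section{Proof of Theorem \ref{manif}}\label{pfman}

Suppose first that $K$ is contractible. Then $M$ is contractible by
Lemma \ref{action}. By Stallings' theorem \cite{St}, the product of a
contractible open smooth $4$-manifold with $\R$ is diffeomorphic to
$\R^5$. This proves part 1.

For part 2, suppose that every finite subcomplex of $K$ collapses to a
graph. By a \emph{$1$-handlebody} we mean a $4$-ball with finitely
many $1$-handles attached so that the result is orientable.

\begin{lm}\label{onehandle}
Every compact subset $Z$ of $M$ lies in a smoothly embedded compact
$1$-handlebody $N\subset M$.
\end{lm}

\begin{proof}
For a finite subcomplex $L$ of $K$, let $N(L)$ be the union of the
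handles corresponding to its vertices, edges and $2$-cells. This is a
compact $4$-manifold whose interior is an open subset of $M$.

The set $Z$ lies in some $\inte M_j$, and a compact neighborhood of
$Z$ there meets only finitely many handles of $M_j$. So
$Z\subset\inte N(L)$ for some finite connected subcomplex $L$.

Let $e$ be a free edge of $L$, lying on a $2$-cell $c$. By Lemma
\ref{tori}, the attaching circle of $h_c$ meets the belt sphere of the
$1$-handle of $e$ transversally in exactly one point. No other
$2$-handle of $N(L)$ runs over this $1$-handle. Hence the two handles
cancel, and $N(L)$ is diffeomorphic to $N(L')$, where $L'$ is the
result of the elementary collapse.

Repeating this, we find that $N(L)$ is diffeomorphic to $N(Y)$ for a
finite connected graph $Y$. So $N(L)$ is a $1$-handlebody. Remove from
it an open collar of the boundary that is disjoint from $Z$. What
remains is the required submanifold $N\subset M$.
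\end{proof}

\begin{lm}\label{ball}
Every compact subset of $M$ lies in the interior of a smoothly
embedded closed $4$-ball.
\end{lm}

\begin{proof}
By Lemma \ref{onehandle}, it suffices to treat a $1$-handlebody
$N\subset M$. Let $D$ be its $0$-handle, and let $D^+\subset M$ be a
slightly larger ball.

The cores of the $1$-handles are disjoint arcs in $M\setminus\inte D$
with endpoints on $\partial D$. The manifold $M$ is simply connected
by Lemma \ref{action}, and hence so is $M\setminus\inte D$. Therefore
these arcs are homotopic, relative to their endpoints, to disjoint
arcs in $\inte D^+\setminus\inte D$.

In a $4$-manifold, homotopic embeddings of a compact $1$-manifold are
isotopic, by general position. By the isotopy extension theorem, some
diffeomorphism of $M$ carries the union of $D$ and the cores into
$\inte D^+$.

Another diffeomorphism of $M$ shrinks $N$ into any given neighborhood
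of this union. So there is a diffeomorphism $f$ of $M$ with
$f(N)\subset\inte D^+$, and $f^{-1}(D^+)$ is the required ball.
\end{proof}

By Lemma \ref{ball}, $M$ is the union of smooth closed balls
$D_1,D_2,\dots$ with $D_i\subset\inte D_{i+1}$. Brown's theorem
\cite{Br} already shows that $M$ is homeomorphic to $\R^4$.

To obtain a diffeomorphism, apply the disc theorem of Palais
\cite{Pa}. It shows that every smooth embedding of $D_i$ in $\R^4$
extends to a smooth embedding of $D_{i+1}$ whose image contains the
round ball of radius $i$ centered at the origin. The union of a
sequence of such extensions is a diffeomorphism from $M$ onto $\R^4$.

This proves part 2 of Theorem \ref{manif}. Together with Theorem
\ref{coll}, it proves Theorem \ref{main}. \qed

\end{document}
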